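\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}

\title{\bf The Efficiency Bound for Vertically Partitioned Data under Two-Party Differential Privacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two institutions hold different variables on the same individuals. They may exchange any number of messages, provided that the conversation is differentially private for each of them. Rates of estimation are known for particular models in this setting, but the counterpart of the Fisher information bound has been missing. We determine it for every regular parametric model, with arbitrary dependence between the two sets of variables and any fixed privacy budgets. The bound is expressed through protocols for a single record. It applies to all interactive protocols, and a one-step moment estimator attains it without knowledge of the parameter. We evaluate it for two-by-two tables, and for Gaussian cross-covariances at independence. The same method gives the asymptotically optimal worst-case error of every two-party counting query on finite alphabets. With three institutions, the corresponding bound fails by an unbounded factor.
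\end{abstract}

\section{INTRODUCTION}

This paper determines how accurately a parameter can be estimated when every record is divided between two holders who must protect their data from each other. Let $Z_i=(X_i,Y_i)$, $i=1,\ldots,n$, be independent with law $P_\theta$, $\theta\in\Theta\subset\mathbb R^p$. One holder, such as a hospital, has the $X_i$. The other, such as an insurer, has the $Y_i$. Their whole conversation must be differentially private, as in the two-party model of McGregor et al.\ (2010). We ask for the smallest asymptotic mean squared error, including its constant.

The answer is known in two neighbouring models. With a trusted curator, privacy has no first-order cost under regularity conditions (Smith, 2011). When each individual randomizes a complete record, the best variance is the inverse of the largest Fisher information of one privatized record (Steinberger, 2024). The two-party model is harder because each message may depend on all $n$ individuals, and because the two databases are dependent.

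For this model, the results that we know concern orders of magnitude. McGregor et al.\ (2010) showed that inner products require error $\sqrt n$ up to a logarithm, which Haitner et al.\ (2022) removed. Chakraborty et al.\ (2025) obtained minimax rates for a correlation, and the preprint arXiv:2612.20070 treats covariance matrices. Auddy et al.\ (2026) obtained rates for linear regression up to logarithmic factors, for protocols that use each block of records once and exchange two messages per block. These results leave open the efficiency bound, and whether protocols that mix and reuse records can outperform those that treat records separately.

We settle both questions for fixed models and budgets. An optimal procedure has a simple form. The holders run a private protocol on each record, producing a transcript $U_i$. They then release noisy averages of local moments $a(X_i,U_i)$ and $b(Y_i,U_i)$. We prove that (i) no interactive protocol improves on this form to first order; (ii) one estimator attains the resulting bound throughout any given compact parameter set; (iii) the same form is optimal for worst-case counting queries; and (iv) it ceases to be optimal with three holders.

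Several ingredients come from earlier work. Supplementing a shared description of the data with local empirical moments is the approach of Han and Amari (1995) to estimation under compression. Combining the moments is an instance of the generalized method of moments (Hansen, 1982). Conditioning on the past of one sequence and the future of the other is standard in interactive source coding and information complexity (Kaspi, 1985; Braverman and Rao, 2011). Our lower bound rests on the observation that this conditioning makes certain regression residuals of different records orthogonal.

Section 2 defines the bound, and Section 3 shows that it applies to every protocol. Section 4 constructs an estimator that attains it. Section 5 contains examples, Section 6 treats counting queries, and Section 7 discusses limitations. Regularity conditions and proofs are in the Appendix.

\section{FORMULATION}

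The variables $X$ and $Y$ take values in standard Borel spaces $\cX$ and $\cY$. Write $s_\theta$ for the score and $I(\theta)$ for the Fisher information of one complete record. The target is $G\theta$ for a fixed matrix $G$, which allows for nuisance parameters. The symbol $\preceq$ denotes the positive semidefinite order.

\subsection{Communication: private protocols}

Holder $j$ has a private random seed $\xi_j$. The seeds are independent of each other and of the data. The holders speak in turn. Each message takes values in a standard Borel space and is a measurable function of the speaker's data, the speaker's seed and the earlier messages. The number of messages is finite but may depend arbitrarily on $n$. The list of messages is the transcript $T$, and an estimator is a function of $T$. A public coin is a message that does not depend on the data.

Fix budgets $\eps_1,\eps_2\in(0,\infty)$ and $\delta_1,\delta_2\in[0,1)$. A protocol is \emph{private} if, for every event $F$,
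\[
\Pr(T\in F\mid x^n,y^n)\le e^{\eps_1}\Pr(T\in F\mid \tilde x^n,y^n)+\delta_1
\]
whenever $x^n$ and $\tilde x^n$ differ in one entry, and the same holds for $y^n$ with $(\eps_2,\delta_2)$. The budgets are \emph{pure} if $\delta_1=\delta_2=0$. Randomized response on a finite set reports the true symbol with $e^{\eps}$ times the probability of each other symbol. It is $\eps$-private, and its transition matrix is invertible.

\subsection{Reduction: one record and two local moments}

Let $\cQ$ be the class of private protocols for $n=1$. Apply $Q\in\cQ$ to a record $(X,Y)$ with law $P$, and call the transcript $U$. Let $\cA$ be the closure in $L^2$ of the sums
\[
a(X,U)+b(Y,U),\qquad a,b\text{ bounded and measurable}.
\]
For a square integrable vector $t=t(X,Y)$, let $\bar t$ be its coordinatewise projection on $\cA$, and put
\[
R(Q;P,t)=E\{(t-\bar t)(t-\bar t)^T\}.
\]
We define the \emph{split information} and the efficiency bound by
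\begin{align}
J_\theta(Q)&=I(\theta)-R(Q;P_\theta,s_\theta)=\Var(\bar s_\theta),\label{J}\\
V(\theta)&=\inf\big\{\tr\big(GJ_\theta(Q)^{-1}G^T\big):\ Q\in\cQ,\ J_\theta(Q)\text{ nonsingular}\big\}.\label{V}
\end{align}
Neither depends on $n$. Since $\cA$ contains all square integrable functions of $U$, the matrix $J_\theta(Q)$ dominates the Fisher information of $U$. It can be much larger. This gain is available because an average over many records can be released at a negligible cost in both privacy and accuracy.

\section{ASYMPTOTIC PROPERTIES}

We begin with a reduction from $n$ records to one, which holds for every $n$ and every law.

\begin{lemma}[Information inequality]\label{main}
Let $Z_1,\ldots,Z_n$ be independent with law $P$, let $t$ be square integrable, and let $T$ be the transcript of a private protocol. There is $Q\in\cQ$ such that
\[
E\Big\{\Var\Big(\sum_{i=1}^n t(Z_i)\,\Big|\,T\Big)\Big\}\succeq nR(Q;P,t).
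\]
\end{lemma}

The score of the transcript is $E\{\sum_i s_\theta(Z_i)\mid T\}$. By the law of total variance, Lemma \ref{main} bounds its Fisher information by $nJ_\theta(Q)$ for some $Q\in\cQ$. Under conditions C.1--C.3 of the Appendix, this leads to a bound for all estimators.

\begin{theorem}[Efficiency bound]\label{lower}
Assume C.1--C.3. For every $\theta_0\in\Theta$,
\begin{equation}\label{risk}
\lim_{c\to\infty}\liminf_{n\to\infty}\ \inf_{T,\widehat\psi}\ \sup_{\|\theta-\theta_0\|\le c/\sqrt n} nE_\theta\|\widehat\psi(T)-G\theta\|^2\ \ge\ V(\theta_0),
\end{equation}
where the infimum is over all private protocols and estimators.
\end{theorem}

The protocols in Theorem \ref{lower} may depend on $\theta_0$ and may revisit every record in every round.

\section{IMPLEMENTATION: a private one-step estimator}

A \emph{design} is a triple $(Q,a,b)$. Here $Q$ is a one-record protocol that is private with budgets $(\eps_j',\delta_j)$ for some $\eps_j'<\eps_j$, and $a,b$ are bounded with values in $\mathbb R^p$. With $g=a(X,U)+b(Y,U)$, set
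\[
m(\theta)=E_\theta g,\qquad D(\theta)=E_\theta(gs_\theta^T),\qquad \Omega(\theta)=\Var_\theta(g).
\]
The sandwich risk of the design is $v=\tr(GD^{-1}\Omega D^{-T}G^T)$, with $v=\infty$ where $D$ is singular. Lemma \ref{designs} supplies a sequence of designs with $\inf_kv_k\le V$ on $\Theta$.

Fix a compact set $\Theta_0\subset\Theta$ and a large integer $K$. The estimator is computed as follows.
\begin{enumerate}[label={Step \arabic*},leftmargin=9ex]
\item On the first $n_0=\lceil n/K\rceil$ records, each holder applies randomized response to a finite discretization of its variable. This gives a pilot estimate $\widetilde\theta\in\Theta_0$ (Lemma \ref{pilot}). Select the first $k\le K$ that minimizes $v_k(\widetilde\theta)+\|D_k(\widetilde\theta)^{-1}\|^2/K$.
\item Run $Q_k$ independently on each of the other $N=n-n_0$ records, obtaining transcripts $U_i$.
\item Holder 1 announces $\widehat a=N^{-1}\sum_i a_k(X_i,U_i)+\zeta_1$. The coordinates of $\zeta_1$ are independent Laplace variables with scale $2\sup\|a_k\|_1/\{N(\eps_1-\eps_1')\}$. Holder 2 announces $\widehat b$ in the same way, with noise $\zeta_2$. Return
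\[
\widehat\theta=\widetilde\theta+D_k(\widetilde\theta)^{-1}\{\widehat a+\widehat b-m_k(\widetilde\theta)\}.
\]
\end{enumerate}

\begin{theorem}[Attainment]\label{upper}
Assume C.1--C.3. The procedure is private. If $K=K_n\to\infty$ slowly enough, then for every $\theta_0\in\Theta_0$ and every $\rho_n\to0$,
\[
\limsup_{n\to\infty}\ \sup_{\theta\in\Theta_0,\ \|\theta-\theta_0\|\le\rho_n}nE_\theta\|G(\widehat\theta-\theta)\|^2\le V(\theta_0).
\]
In particular, equality holds in \eqref{risk}.
\end{theorem}

The procedure, including the sequence $K_n$, does not depend on $\theta_0$.

\section{EXAMPLES}

In this section the budgets are pure and $\tau_j=\tanh(\eps_j/2)$. Consider first a table $p_{xy}\propto\exp(\theta_1x+\theta_2y+\theta_3xy)$, $x,y\in\{0,1\}$. The target is the log odds ratio $\theta_3$. Without privacy, its variance bound is given by Woolf's formula $W=\sum_{x,y}1/p_{xy}$.

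\begin{proposition}[Two-by-two tables]\label{table}
Let $k_j$ be the kernel of binary randomized response with budget $\eps_j$. Then
\[
\frac1{V(\theta)}=\frac1W-\sum_{x^*,y^*}\Big\{\sum_{x,y}\frac1{p_{xy}\,k_1(x^*\mid x)\,k_2(y^*\mid y)}\Big\}^{-1}.
\]
\end{proposition}

At the uniform table, $V=16/(\tau_1^2+\tau_2^2-\tau_1^2\tau_2^2)$. Randomized responses without local moments give $16/(\tau_1^2\tau_2^2)$. Randomized response by holder 1 alone, followed by local moments, gives $16/\tau_1^2$. For $\eps_1=\eps_2=1$, these three values are $41.9$, $350.8$ and $74.9$.

Next let $X\in\mathbb R^{d_1}$ and $Y\in\mathbb R^{d_2}$ be jointly Gaussian and each standard normal. Let $\theta$ list the entries of their cross-covariance matrix, and take $G=\Id$. Define $\iota_1$ as the supremum of $E\|E(X\mid X^*)\|^2$ over $\eps_1$-private channels $X\mapsto X^*$ with finitely many outputs. Define $\iota_2$ likewise from $Y$.

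\begin{proposition}[Gaussian cross-covariance]\label{gauss}
At $\theta=0$,
\[
V(0)=\frac{d_1d_2}{1-(1-\iota_1/d_1)(1-\iota_2/d_2)},\qquad \frac{2\tau_j^2}{\pi}\le\iota_j\le\frac{(e^{\eps_j}-1)^2}{2\pi}.
\]
Hence $V(0)\sim2\pi d_1d_2/(\eps_1^2/d_1+\eps_2^2/d_2)$ as $\eps_1,\eps_2\to0$.
\end{proposition}

Definition \eqref{J} extends to three holders by adding a third summand to $\cA$. The lower bound does not extend. Let the holders have signs $X,Y,S\in\{-1,1\}$ with law $\{1+(1-2\theta)xys\}/8$, where $0<\theta<1/2$. Give each the budget $\eps$, and put $\tau=\tanh(\eps/2)$.

\begin{proposition}[Three holders]\label{three}
In this model $J_\theta(Q)\le16e^{3\eps}/(1-\theta)$ for every private one-record protocol. For every integer $k\ge1$, however, the local minimax risk in \eqref{risk} is at most $\{4k\tau^6(1-2\theta_0)^{2k-2}\}^{-1}$.
\end{proposition}

With $k=\lceil1/\theta_0\rceil$, the risk is $O(\theta_0)$ as $\theta_0\to0$, while the analogue of $V(\theta_0)$ stays bounded away from zero. The protocol uses parities of many records, an idea due to K\"orner and Marton (1979).

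\section{APPLICATION TO COUNTING QUERIES}

Lemma \ref{main} also applies to fixed databases, the original setting of McGregor et al.\ (2010). Let $\cX$ and $\cY$ be finite, and let $f:\cX\times\cY\to\mathbb R$. Define
\[
M_n(f)=\inf_{T,\widehat F}\ \max_{x^n,y^n}E\Big[\Big\{\widehat F(T)-\sum_{i=1}^nf(x_i,y_i)\Big\}^2\,\Big|\,x^n,y^n\Big],
\]
with the infimum over private protocols and estimators. Let $C(f)$ be the infimum of $\max_{x,y}\Var(g\mid x,y)$ over $Q\in\cQ$ and sums $g=a(X,U)+b(Y,U)$, with $a,b$ bounded, such that $E(g\mid x,y)=f(x,y)$ for all $x,y$.

\begin{theorem}[Worst-case error]\label{count}
For every $f$ and all fixed budgets, $M_n(f)/n\to C(f)$.
\end{theorem}

\section{DISCUSSION}

With two holders, the only computation across records that is needed for first-order efficiency is the averaging of local moments, together with a pilot estimate. With three holders, other ways of mixing records can help without limit.

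Our results have three limitations. First, the model and budgets are fixed as $n$ grows. The rates of Auddy et al.\ (2026) allow growing dimensions and shrinking budgets, and Theorem \ref{upper} does not cover those regimes. Second, \eqref{V} is a variational formula. We do not bound the number of messages needed in its one-record protocols in general, and the designs in Theorem \ref{upper} come from an existence argument. Third, the holders are assumed to follow the protocol, and privacy is information-theoretic. The lower bounds do not apply to privacy based on cryptographic assumptions.

\appendix
\section{APPENDIX: regularity conditions and proofs}

The set $\Theta$ is open, and $P_\theta$ has density $p_\theta$ with respect to a $\sigma$-finite measure $\mu$, which need not be a product.
\begin{enumerate}[label=C.\arabic*]
\item The map $\theta\mapsto\sqrt{p_\theta}\in L^2(\mu)$ is continuously Fr\'echet differentiable, with derivative $s_\theta\sqrt{p_\theta}/2$.
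\item The matrix $I(\theta)$ is nonsingular for every $\theta$.
\item The map $\theta\mapsto P_\theta$ is injective.
\end{enumerate}
By C.1, the mean of any bounded function $\phi(X,Y)$ is continuously differentiable in $\theta$, with derivative $E_\theta(\phi s_\theta^T)$.

We will use the following stability property. For a fixed vector $u$, the quantity $\{u^TR(Q;P,t)u\}^{1/2}$ is the distance from $u^Tt$ to $\cA$. It is therefore $1$-Lipschitz in $u^Tt\in L^2(P)$. It changes by a factor $1+O(\eta)$ when $P$ is replaced by a law whose density with respect to $P$ lies in $[1-\eta,1+\eta]$. Both statements are uniform in $Q$.

The next lemma is the familiar rectangle property of protocols.

\begin{lemma}\label{rect}
Let $A$ and $B$ be conditionally independent given $C$. Suppose that the data and seed of holder 1 are functions of $(A,C)$, and those of holder 2 are functions of $(B,C)$. Then $A$ and $B$ remain conditionally independent given $C$ and any initial part of the transcript.
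\end{lemma}

\begin{proof}
Conditional independence is preserved when a function of $(A,C)$, or of $(B,C)$, is added to $C$. Add the messages one at a time.
\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
Write $X_{<i}=(X_1,\ldots,X_{i-1})$, and use similar notation for other ranges. Put $U_i=(T,X_{<i},Y_{>i})$. Let $r_i$ be the residual of $t(Z_i)$ after projection on the closure of the sums $a(X_i,U_i)+b(Y_i,U_i)$. Then $r_i$ is a function of $(T,X_{\le i},Y_{\ge i})$, and
\[
E(r_i\mid X_i,U_i)=E(r_i\mid Y_i,U_i)=0,\qquad E\{t(Z_i)r_i^T\}=E(r_ir_i^T).
\]
Since the records are independent, $(X_{\ge i},\xi_1)$ and $(Y_{<i},\xi_2)$ are conditionally independent given $(X_{<i},Y_{\ge i})$. By Lemma \ref{rect}, they remain so given $T$ as well. Hence
\begin{equation}\label{past}
E(r_i\mid T,X_{<i},Y^n)=E(r_i\mid Y_i,U_i)=0.
\end{equation}
The same argument, starting from $(X_{\le i},Y_{>i})$, gives
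\begin{equation}\label{future}
E(r_i\mid T,X^n,Y_{>i})=E(r_i\mid X_i,U_i)=0.
\end{equation}
For $j<i$, both $t(Z_j)$ and $r_j$ are functions of the conditioning variables in \eqref{past}. For $j>i$, they are functions of those in \eqref{future}. Thus $r_i$ is orthogonal to $t(Z_j)$ and $r_j$ for all $j\ne i$, and to all square integrable functions of $T$.

Set $r=\sum_ir_i$ and $\Delta=\sum_it(Z_i)-E\{\sum_it(Z_i)\mid T\}$. We have shown that $E(\Delta r^T)=E(rr^T)=\sum_iE(r_ir_i^T)$. Therefore
\begin{equation}\label{sum}
E(\Delta\Delta^T)=E(rr^T)+E\{(\Delta-r)(\Delta-r)^T\}\succeq\sum_iE(r_ir_i^T).
\end{equation}

It remains to construct $Q$. A public coin selects $i$ uniformly and draws $(X_{<i},Y_{>i})$ from its law under $P^n$. Holder 1 privately draws $X_{>i}$ given $Y_{>i}$, and holder 2 privately draws $Y_{<i}$ given $X_{<i}$. They place their real inputs in position $i$ and run the given protocol. The transcript is $U=(i,U_i)$.

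The artificial records are independent of the real inputs. Conditionally on them and on $i$, the privacy inequalities hold by assumption. Averaging preserves these inequalities, so $Q\in\cQ$. If the real record has law $P$, the simulated database has law $P^n$. Since $U$ contains $i$, projection on $\cA$ is performed separately for each $i$. Hence $nR(Q;P,t)$ equals the right side of \eqref{sum}.
\end{proof}

\begin{lemma}\label{pilot}
Assume C.1--C.3, and let $\Theta_0$ be compact. There are finite partitions of $\cX$ and $\cY$ such that randomized response on their cells, denoted $Q_0$, has $J_\theta(Q_0)$ nonsingular on $\Theta_0$. From $n_0$ runs of $Q_0$ one can compute $\widetilde\theta\in\Theta_0$ with $\sup_{\theta\in\Theta_0}E_\theta\|\widetilde\theta-\theta\|^4=O(n_0^{-2})$.
\end{lemma}

\begin{proof}
Take refining sequences of finite partitions that generate the two $\sigma$-fields. Let $\pi_l(\theta)$ be the vector of probabilities of the product cells at level $l$. By martingale convergence, the conditional expectation of $s_\theta$ given the cell tends to $s_\theta$ in $L^2$. By C.2, the derivative of $\pi_l$ at $\theta$ has rank $p$ for large $l$. Then $\pi_l$ is injective with full-rank derivative near $\theta$, and refinement preserves both properties.

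By compactness, at some level the derivative has full rank on $\Theta_0$, and all distinct pairs of points closer than some $\rho>0$ are separated. The other pairs form a compact set. By C.3 each is separated at some level, and separation is an open condition. Thus some $\pi_l$ is injective with full-rank derivative on $\Theta_0$, and so has a Lipschitz inverse there.

The output probabilities $q(\theta)$ of $Q_0$ are an invertible linear image of $\pi_l(\theta)$. Hence the Fisher information of the output is nonsingular, and so is $J_\theta(Q_0)$. Let $\widetilde\theta$ be a measurable minimizer of $\|\widehat q-q(\cdot)\|$ on $\Theta_0$, where $\widehat q$ lists the observed frequencies. Then $\|\widetilde\theta-\theta\|$ is at most a constant times $\|\widehat q-q(\theta)\|$, which gives the moment bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Write $P=P_{\theta_0}$ and $s=s_{\theta_0}$. Let $\cJ$ be the closure of $\{J_{\theta_0}(Q):Q\in\cQ\}$. Choosing between protocols by a public coin averages their split informations, so $\cJ$ is compact and convex. By Lemma \ref{pilot}, it contains a nonsingular matrix $J_0$.

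Fix $c>0$ and $\eta\in(0,1)$. Choose a bounded $t$ with $E_Pt=0$ and $E_P\|t-s\|^2\le\eta^2$. For $\|h\|\le c$ and large $n$, define
\begin{equation}\label{tilt}
dP_{n,h}=(1+h^Tt/\sqrt n)\,dP,\qquad t_h=\frac{t}{1+h^Tt/\sqrt n}.
\end{equation}
By C.1, the root densities of $P_{n,h}$ and $P_{\theta_0+h/\sqrt n}$ are within $\{c\eta/2+o(1)\}/\sqrt n$ in $L^2(\mu)$, uniformly in $h$. Their $n$-fold products are therefore within $c\eta/2+o(1)$ in total variation.

Given an estimator, let $\widehat z$ be the projection of $\sqrt n(\widehat\psi-G\theta_0)$ on the convex set $\{Gh:\|h\|\le c\}$. Projection does not increase the loss, and the loss is now at most $4c^2\|G\|^2$. Replacing the model by \eqref{tilt} thus changes the risk by at most $2c^3\|G\|^2\eta+o(1)$.

Under \eqref{tilt}, the density of $T$ relative to its law at $h=0$ is $E_P\{\prod_i(1+h^Tt(Z_i)/\sqrt n)\mid T\}$. This is a positive polynomial in $h$ with bounded coefficients. Its Fisher information is
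\[
I_n(h)=\frac1n\Var_h\Big[E_h\Big\{\sum_it_h(Z_i)\,\Big|\,T\Big\}\Big].
\]
By Lemma \ref{main} and stability, there is $Q_h\in\cQ$ with
\[
I_n(h)\preceq\Var_h(t_h)-R(Q_h;P_{n,h},t_h)\preceq J_{\theta_0}(Q_h)+L\eta\,\Id
\]
for large $n$, uniformly in $h$ and the protocol. Here $L$ depends only on $I(\theta_0)$. The set of symmetric matrices dominated by $J+L\eta\,\Id$ for some $J\in\cJ$ is closed and convex. It therefore contains every average of $I_n(h)$.

Give $h$ a smooth prior $\pi$ supported in $\{\|h\|<c\}$, with Fisher information $I_\pi\preceq L'c^{-2}\Id$. Rescaling a fixed density gives such a prior with $L'$ independent of $c$. The van Trees inequality (see Gill and Levit, 1995) states that
\[
\int E_h\|\widehat z-Gh\|^2\,d\pi(h)\ge\tr\Big\{G\Big(\int I_n\,d\pi+I_\pi\Big)^{-1}G^T\Big\}.
\]
Let $n\to\infty$ and then $\eta\to0$. For this $c$, the limit inferior in \eqref{risk} is at least
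\[
\min_{J\in\cJ}\tr\{G(J+L'c^{-2}\Id)^{-1}G^T\}.
\]
Fix $\gamma\in(0,1)$. For large $c$ and every $J\in\cJ$,
\[
(1-\gamma)(J+L'c^{-2}\Id)\preceq(1-\gamma)J+\gamma J_0.
\]
The right side is a nonsingular element of $\cJ$. Hence the minimum is at least $(1-\gamma)V(\theta_0)$. Let $\gamma\to0$.
\end{proof}

\begin{lemma}\label{designs}
(a) For $Q\in\cQ$ and $\gamma\in(0,1)$, there is a one-record protocol with budgets $(\eps_j',\delta_j)$, $\eps_j'<\eps_j$, whose transcript law is within $2\gamma$ of that of $Q$ in total variation for every input.

(b) Under C.1--C.3, there is a sequence of designs with $\inf_kv_k\le V$ on $\Theta$.
\end{lemma}

\begin{proof}
(a) This is a form of privacy amplification by subsampling. Each holder secretly replaces its input by a fixed symbol with probability $\gamma$, and they run $Q$. Fix $y$ and an event, and average over the replacement made by holder 2. Let $\alpha,\alpha',\alpha_0$ be the probabilities of the event when holder 1 uses $x$, $x'$ and the fixed symbol. Put $\beta=\min(\alpha',\alpha_0)$. Privacy gives $\alpha\le e^{\eps_1}\beta+\delta_1$, so
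\[
(1-\gamma)(\alpha-\alpha')\le(1-\gamma)(e^{\eps_1}-1)\{(1-\gamma)\alpha'+\gamma\alpha_0\}+\delta_1.
\]
This is the privacy inequality for the new protocol with $e^{\eps_1'}=1+(1-\gamma)(e^{\eps_1}-1)$. Holder 2 is treated in the same way.

(b) Fix $\theta$, and $Q$ with $J_\theta(Q)$ nonsingular. Choose bounded $a,b$ such that $a+b\to\bar s_\theta$ in $L^2$. Then $D(\theta)$ and $\Omega(\theta)$ both tend to $J_\theta(Q)$. For fixed $a,b$, part (a) changes these matrices by $O(\gamma)$. So the infimum of $v(\theta)$ over all designs is at most $V(\theta)$.

For each rational $r$, the sets $\{\theta:v(\theta)<r\}$, indexed by designs, are open. Countably many of them cover their union. Collect the corresponding designs over all rational $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Consider a change in one $X_i$. If record $i$ belongs to the pilot, Step 1 is $\eps_1$-private, and the later steps are post-processing given the unchanged data. Otherwise, condition on Step 1. Step 2 is $(\eps_1',\delta_1)$-private. Given Step 2, the Laplace release $\widehat a$ is $(\eps_1-\eps_1')$-private, and the law of $\widehat b$ is unaffected. Budgets add under adaptive composition (Dwork and Roth, 2014), which gives $(\eps_1,\delta_1)$. The argument for $Y_i$ is the same.

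By Lemmas \ref{pilot} and \ref{designs} and compactness, for large $K$ every $\theta\in\Theta_0$ has some nonsingular $D_k(\theta)$ with $k\le K$. Fix such a $K\ge2$. The function
\[
w_K=\min_{k\le K}\big(v_k+\|D_k^{-1}\|^2/K\big)
\]
is finite and continuous on $\Theta_0$, because each term is continuous with values in $[0,\infty]$. In particular, $D_k(\widetilde\theta)^{-1}$ is bounded for the selected $k$. Dropping the index $k$, write
\[
\widehat\theta-\theta=D(\widetilde\theta)^{-1}\{\widehat a+\widehat b-m(\theta)\}+D(\widetilde\theta)^{-1}\{m(\theta)-m(\widetilde\theta)-D(\widetilde\theta)(\theta-\widetilde\theta)\}.
\]
Given Step 1, the second term is constant. The first is centred, and $\widehat a+\widehat b$ has variance $\Omega(\theta)/N+O(N^{-2})$. Let $d=\|\widetilde\theta-\theta\|$. By uniform continuity and uniform differentiability on $\Theta_0$, there is a bounded function $\omega$, with $\omega(d)\to0$ as $d\to0$, such that
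\[
E_\theta\{\|G(\widehat\theta-\theta)\|^2\mid\text{Step 1}\}\le\frac{w_K(\theta)+\omega(d)}{N}+O(N^{-2})+d^2\omega(d).
\]
Lemma \ref{pilot} and the Cauchy--Schwarz inequality give $E_\theta\omega(d)\to0$ and $nE_\theta\{d^2\omega(d)\}\to0$, uniformly on $\Theta_0$. Hence there is $n_K$ such that
\[
nE_\theta\|G(\widehat\theta-\theta)\|^2\le\frac{w_K(\theta)}{1-1/K}+\frac1K\qquad(n\ge n_K,\ \theta\in\Theta_0).
\]
Let $K_n\to\infty$ with $n\ge n_{K_n}$ for large $n$. If $v_k(\theta_0)<\infty$, then $v_k$ and $D_k^{-1}$ are continuous near $\theta_0$, so the limit superior in the theorem is at most $v_k(\theta_0)$. Take the infimum over $k$. Equality in \eqref{risk} follows by taking $\Theta_0$ to be a closed ball around $\theta_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{table}]
We first recall why randomized response dominates every protocol on two bits (Kairouz et al., 2015). Run $Q$ on independent uniform bits, and let $\nu$ be the law of $U$. By Lemma \ref{rect}, $Q(du\mid x,y)=\alpha_u(x)\beta_u(y)\,\nu(du)$, where $\alpha_u/2$ and $\beta_u/2$ are the two posteriors. Privacy gives $\alpha_u(x)\le e^{\eps_1}\alpha_u(1-x)$ almost everywhere. So $\alpha_u$ is a nonnegative combination of $k_1(0\mid\cdot)$ and $k_1(1\mid\cdot)$, and likewise for $\beta_u$. Thus
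\[
Q(du\mid x,y)=\sum_{x^*,y^*}k_1(x^*\mid x)\,k_2(y^*\mid y)\,\nu_{x^*y^*}(du)
\]
for nonnegative measures $\nu_{x^*y^*}$. Each has mass one, since $k_1\otimes k_2$ is an invertible stochastic matrix. We may therefore generate $U$ from the randomized responses $(X^*,Y^*)$.

Let $r^*$ be the residual of $s_\theta$ for the transcript $(X^*,Y^*)$. Given $(X^*,Y^*)$, the variable $U$ is independent of $(X,Y)$. Hence $r^*$ is orthogonal to every $a(X,U)+b(Y,U)$, as well as to $s_\theta-r^*$. It follows that $R(Q;P_\theta,s_\theta)\succeq E(r^*r^{*T})$, so randomized response is optimal in \eqref{V}.

Fix $(x^*,y^*)$ and put $q_{xy}=p_{xy}k_1(x^*\mid x)k_2(y^*\mid y)$. In $L^2(q)$, the orthogonal complement of the additive functions is spanned by $(-1)^{x+y}/q_{xy}$. This function has squared norm $\sum_{x,y}1/q_{xy}$, and its inner product with $s_\theta$ is $e_3=(0,0,1)^T$. So the optimal split information is $I(\theta)-we_3e_3^T$, where $w$ is the sum over $(x^*,y^*)$ in the statement. Since $\{I(\theta)^{-1}\}_{33}=W$, taking a Schur complement gives $1/V=1/W-w$.
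\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
At $\theta=0$ the score is $X\otimes Y$, and $X,Y$ are conditionally independent given $U$ by Lemma \ref{rect}. The residual is therefore $\{X-E(X\mid U)\}\otimes\{Y-E(Y\mid U)\}$, and
\[
J_0(Q)=\Id-E\{\Var(X\mid U)\otimes\Var(Y\mid U)\}.
\]
We claim that
\begin{equation}\label{prod}
E\{\tr\Var(X\mid U)\,\tr\Var(Y\mid U)\}\ge(d_1-\iota_1)(d_2-\iota_2).
\end{equation}
The proof uses separate convexity, in the manner of Ma and Ishwar (2013).

Let $\widetilde X,\widetilde Y$ be the conditional means of $X,Y$ on finite partitions with cells of positive probability. Let $\pi_l$ and $\pi_l'$ be the posterior laws of the two cells after $l$ messages. By privacy and the independence of $X$ and $Y$, almost surely $\pi_l$ lies in the polytope of laws $\pi$ such that
\[
\pi(x)/\pi_0(x)\le e^{\eps_1}\pi(x')/\pi_0(x')\qquad\text{for all cells }x,x'.
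\]
Let $\sigma_1(\pi)=\tr\Var_\pi(\widetilde X)$, and let $\phi_1\ge0$ be its largest convex minorant on this polytope. Define $\sigma_2$ and $\phi_2$ likewise.

When holder 1 speaks, $\pi_l$ takes a martingale step, and $\pi_l'$ is unchanged by Lemma \ref{rect}. The roles are reversed when holder 2 speaks. So $\phi_1(\pi_l)\phi_2(\pi_l')$ is a submartingale, and the final expectation of $\sigma_1\sigma_2$ is at least $\phi_1(\pi_0)\phi_2(\pi_0')$.

By Carath\'eodory's theorem, $\phi_1(\pi_0)=\sum_u\lambda_u\sigma_1(\pi^u)$ for a finite convex decomposition $\pi_0=\sum_u\lambda_u\pi^u$ in the polytope. The channel $\lambda_u\pi^u(x)/\pi_0(x)$ is $\eps_1$-private. Hence
\[
\phi_1(\pi_0)^{1/2}\ge(d_1-\iota_1)^{1/2}-\|X-\widetilde X\|_{L^2},
\]
and similarly for $\phi_2$. Refine the partitions so that $\widetilde X\otimes\widetilde Y\to X\otimes Y$ in $L^2$. Stability now gives \eqref{prod}.

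The lower bound on $V(0)$ follows from \eqref{prod} and $\tr J^{-1}\ge(d_1d_2)^2/\tr J$. For the upper bound, let each holder apply a nearly optimal channel after an independent, public, uniformly random orthogonal transformation. Then $J_0(Q)$ approaches $\{1-(1-\iota_1/d_1)(1-\iota_2/d_2)\}\Id$.

Randomized response on the sign of one coordinate gives $\iota_1\ge2\tau_1^2/\pi$. For any output of a private channel, rescale its likelihood $\ell$ so that $1\le\ell\le e^{\eps_1}$. For a unit vector $u$,
\[
\frac{E\{u^TX\,\ell(X)\}}{E\ell(X)}\le(e^{\eps_1}-1)E(u^TX)_+=\frac{e^{\eps_1}-1}{\sqrt{2\pi}}.
\]
This gives the upper bound on $\iota_1$. The bounds on $\iota_2$ follow in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
A sum of three local moments has the form $g=\alpha_0+\alpha_1X+\alpha_2Y+\alpha_3S$, where $\alpha=\alpha(U)$. Thus $|g|\le2\|\alpha\|$. For fixed $U$, the average of $g^2$ over the four inputs with $xys=1$ is $\|\alpha\|^2$.

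Let $L$ be the maximum of $E(\|\alpha\|^2\mid x,y,s)$ over the eight inputs. The laws of $U$ under any two inputs are within a factor $e^{3\eps}$, so $Eg^2\ge(1-\theta)e^{-3\eps}L$. Each input probability has derivative $\pm1/4$ in $\theta$, so $|E(gs_\theta)|\le4\sqrt L$. The first assertion follows from $J_\theta(Q)=\sup_g\{E(gs_\theta)\}^2/Eg^2$.

Now divide the records into blocks of size $k$. Each holder releases a randomized response of the product of its signs in each block. This protocol is private. The products of the three releases are independent across blocks, with variance at most one and mean $m(\theta)=\tau^3(1-2\theta)^k$. Let $\widehat m$ be their average. The estimator $\theta_0+\{\widehat m-m(\theta_0)\}/m'(\theta_0)$ has limiting local risk at most $k/m'(\theta_0)^2$, which is the stated value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
For $Q\in\cQ$ and $g=a+b$ with $a,b$ bounded, define the vectors
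\[
\beta(x,y)=E(g-f\mid x,y),\qquad\sigma(x,y)=E\{(g-f)^2\mid x,y\}.
\]
Public coins show that the attainable pairs $(\beta,\sigma)$ form a convex set. Randomized response with budgets $\eps_j/2$ gives an unbiased estimator of any function of $(x,y)$, bounded by a constant times the maximum modulus of that function. In particular, every $\beta$ is attainable.

\emph{Upper bound.} Take a nearly optimal triple in the definition of $C(f)$, and apply Lemma \ref{designs}(a). This creates a bias $\beta=O(\gamma)$ and changes $\sigma$ by $O(\gamma)$. With public probability $\gamma$, use instead the randomized response estimator of $f-(1-\gamma)\beta/\gamma$, which is bounded uniformly in $\gamma$. The mixture is unbiased, has $\eps_j'<\eps_j$, and changes $\sigma$ by a further $O(\gamma)$.

Run this protocol independently on every record, and release the two sums of local moments with Laplace noise, as in Step 3. The worst-case error is at most $n\max\sigma+O(1)$. Hence $\limsup M_n(f)/n\le C(f)$.

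\emph{Lower bound.} The infimum of $\max\sigma$ for a given $\beta$ is a finite convex function of $\beta$, equal to $C(f)$ at zero. A subgradient at zero gives a vector $\lambda$ such that $\max\sigma+2\langle\lambda,\beta\rangle\ge C(f)$ for all attainable pairs. By the minimax theorem, $\max\sigma$ may be replaced by the mean of $\sigma$ under a single law $P_0$.

Fix $\gamma>0$. Let $P=(P_0+\gamma P_1)/(1+\gamma)$, where $P_1$ is uniform, and put $t=\lambda/\{(1+\gamma)P\}$ and $C'=C(f)/(1+\gamma)$. Since $\sigma\ge0$, we have $E_P\{(g-f)^2+2t(g-f)\}\ge C'$ for all $Q$ and $g$. Equivalently,
\[
R(Q;P,f-t)\ge C'+E_Pt^2\qquad\text{for all }Q\in\cQ.
\]
Centring $t$ leaves the left side unchanged and does not increase the right side. We may thus assume $E_Pt=0$.

Consider an $n$-record protocol with worst-case mean squared error $M$. Draw the records from $P_{n,h}$ in \eqref{tilt}, with scalar $|h|\le c$. Let $e=\widehat F-\sum_if(Z_i)$ and $B(h)=E_he$. Lemma \ref{main} and stability give, uniformly in $h$ and the protocol,
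\[
E_h\Big\{e+\sum_it_h(Z_i)\Big\}^2\ge E_h\Var_h\Big(\sum_i(f-t_h)(Z_i)\,\Big|\,T\Big)\ge n\{C'+E_Pt^2-o(1)\}.
\]
On the left, $E_h\{\sum_it_h(Z_i)\}^2=n\{E_Pt^2+o(1)\}$ and $E_h\{e\sum_it_h(Z_i)\}=\sqrt n\,B'(h)$. Therefore $M+2\sqrt n\,B'(h)\ge n\{C'-o(1)\}$. Averaging over $h\in[-c,c]$ and using $|B|\le\sqrt M$, we obtain
\[
\frac Mn+\frac2c\sqrt{\frac Mn}\ge C'-o(1).
\]
Let $n\to\infty$, then $c\to\infty$, and finally $\gamma\to0$.
\end{proof}

\section*{REFERENCES}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}\small
\item Auddy, A., Cai, T.~T., and Chakraborty, A. (2026). Interaction and minimax rates in differentially private vertical federated linear regression. arXiv:2612.06230.
\item Braverman, M. and Rao, A. (2011). Information equals amortized communication. In \emph{Proceedings of FOCS}.
\item Chakraborty, A., Auddy, A., and Cai, T.~T. (2025). When data can't meet: estimating correlation across privacy barriers. In \emph{Advances in Neural Information Processing Systems}.
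\item Dwork, C. and Roth, A. (2014). The algorithmic foundations of differential privacy. \emph{Foundations and Trends in Theoretical Computer Science}, 9.
\item Gill, R.~D. and Levit, B.~Y. (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli}, 1.
\item Haitner, I., Mazor, N., Silbak, J., and Tsfadia, E. (2022). On the complexity of two-party differential privacy. In \emph{Proceedings of STOC}.
\item Han, T.~S. and Amari, S. (1995). Parameter estimation with multiterminal data compression. \emph{IEEE Transactions on Information Theory}, 41.
\item Hansen, L.~P. (1982). Large sample properties of generalized method of moments estimators. \emph{Econometrica}, 50.
\item Kairouz, P., Oh, S., and Viswanath, P. (2015). Secure multi-party differential privacy. In \emph{Advances in Neural Information Processing Systems}.
\item Kaspi, A.~H. (1985). Two-way source coding with a fidelity criterion. \emph{IEEE Transactions on Information Theory}, 31.
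\item K\"orner, J. and Marton, K. (1979). How to encode the modulo-two sum of binary sources. \emph{IEEE Transactions on Information Theory}, 25.
\item Ma, N. and Ishwar, P. (2013). The infinite-message limit of two-terminal interactive source coding. \emph{IEEE Transactions on Information Theory}, 59.
\item McGregor, A., Mironov, I., Pitassi, T., Reingold, O., Talwar, K., and Vadhan, S. (2010). The limits of two-party differential privacy. In \emph{Proceedings of FOCS}.
\item Smith, A. (2011). Privacy-preserving statistical estimation with optimal convergence rates. In \emph{Proceedings of STOC}.
\item Steinberger, L. (2024). Efficiency in local differential privacy. \emph{Annals of Statistics}, 52.
\item \emph{Tight bounds for vertically distributed differentially private covariance estimation via a quasi-Gaussian exponential mechanism} (2026). Preprint, arXiv:2612.20070.
\end{list}

\end{document}
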